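# Counterexamples to the Gao–Douglas conjecture on stable closed geodesics of Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Closed geodesics are nonconstant and may be multiply covered. A closed geodesic γ is **stable** if its index form

$$\mathcal I(Y,Y)=\int |Y'|^2-\langle R(Y,\gamma')\gamma',Y\rangle$$

is nonnegative on periodic vector fields. It is **locally minimizing** if no C¹-nearby closed curve is shorter. Locally minimizing implies stable.

A *family* is a connected component of the set of closed geodesics. Let N(L) be the number of families of length at most L that contain a stable geodesic. Ricci-flat metrics are real analytic, so N(L) is finite on a compact Ricci-flat manifold (see [L, §1]).

Gao and Douglas [GD] conjectured, from the modular invariance of sigma models, that a compact Calabi–Yau manifold of real dimension D has locally minimizing closed geodesics, and that their number grows like L^D. Lye states the conjecture with the weaker notion of stability.

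**Conjecture** ([GD], [L, Conjecture 1]). *Every compact Ricci-flat Calabi–Yau manifold of real dimension D has a stable closed geodesic, and N(L) ~ cL^D with c > 0.*

Lye also asks whether this growth law holds on every compact Ricci-flat manifold [L, Question 1].

### Previous results

- Bourguignon and Yau [BY] proved that a closed geodesic in a hyperkähler 4-manifold is stable exactly when the curvature tensor vanishes along it.
- Bourguignon ([Bou, Théorème 2.9], as quoted in [L]) proved that a nonflat hyperkähler 4-manifold has no locally minimizing closed geodesic. So the literal wording of [GD] fails when D = 4. This says nothing about D > 4. Nor does it decide the conjecture above, since stable closed geodesics do occur on nonflat hyperkähler 4-manifolds [O].
- Lye [L] proved that on Kummer surfaces near the orbifold limit, stable closed geodesics avoid a neighbourhood of the exceptional divisor. Oliveira [O] proved that they avoid the bubble regions of certain collapsing K3 surfaces. Neither excludes them from the rest of the manifold.

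### New results

Let n be 2 or 3. Let T = ℂⁿ/Λ be a flat torus whose lattice is invariant under the scalar e^{2πi/n}, and let P ⊂ T be the finite fixed set. Blowing up the singular points of T/ℤₙ gives a simply connected Calabi–Yau manifold Xₙ. Thus X₂ is a Kummer K3 surface and X₃ has holonomy SU(3).

Fix numbers a_p > 0 for p ∈ P. Let g_ε be the Ricci-flat Kähler metric obtained by resolving each p at scale εa_p, as in §3.

**Theorem 1.** *For all small ε:*

*(a) (X₂, g_ε) has no stable closed geodesic.*

*(b) The stable closed geodesics of (X₃, g_ε) have bounded length, so N(L) is bounded.*

*Both statements also hold for all nearby Ricci-flat Kähler metrics.*

So both assertions of the conjecture are false, the growth law fails for threefolds too, and Lye's question has a negative answer.

**Theorem 2.** *For every Ricci-flat Kähler metric on a K3 surface, N(L) = O(L²).*

The next theorem extends Bourguignon's theorem to all dimensions. It refutes the original wording of [GD] for every holonomy group Sp(n), n ≥ 2. A **quaternionic flat** in a hyperkähler manifold M is an isometric immersion ℍ → M with ℍ-linear differential.

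**Theorem 3.** *(a) A locally minimizing closed geodesic in a complete hyperkähler manifold lies in a quaternionic flat.*

*(b) Let S be a projective K3 surface and n ≥ 2. There is a nonempty open set of hyperkähler metrics on the Hilbert scheme S^{[n]} with no locally minimizing closed geodesic.*

In the other direction, we give what are, to my knowledge, the first locally minimizing closed geodesics on a simply connected compact Ricci-flat manifold.

**Theorem 4.** *There is a simply connected projective Calabi–Yau threefold which, for every m, has a Ricci-flat Kähler metric with at least m geometrically distinct locally minimizing closed geodesics.*

I do not decide whether some threefold with holonomy SU(3) has no stable closed geodesic at all.

### Method

The starting point is an idea of Legendre and Rollin [LR]. At a degenerate critical point of volume in a Kähler manifold, they solve the Euler–Lagrange equation up to a finite-dimensional obstruction. This gives a reduced volume function of finitely many variables. Its minimum over a compact group orbit is a true solution for the deformed metric.

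Theorem 4 applies this idea to length. Theorem 3 uses it in reverse: in a hyperkähler manifold, the reduced function obeys a strong maximum principle. Theorem 1 looks at the first-order effect of the Kähler deformation on the degenerate families of geodesics of a flat torus. Its new ingredient is a meromorphic continuation, which shows that the linearized curvature vanishes along no line.

## 2. Flat geodesics

Call a geodesic γ: ℝ → M **flat** if R(·,γ′)γ′ ≡ 0. On a compact manifold, a limit of unit-speed flat geodesics for smoothly converging metrics is flat. So having no flat geodesic is an open condition on the metric.

The following argument is classical.

**Lemma 2.1.** *If a compact Ricci-flat manifold has stable closed geodesics of unbounded length, then it has a flat geodesic.*

*Proof.* Take a limit γ: ℝ → M of unit-speed stable closed geodesics whose lengths tend to infinity. Its index form is nonnegative on compactly supported fields.

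Let Y be such a field and e₁,…,e_D a parallel orthonormal frame. Choose cutoffs χ_k equal to 1 on the support of Y, with ∫(χ_k′)² → 0. Since Ric = 0,

$$\sum_i\mathcal I(\chi_ke_i,\chi_ke_i)=D\int(\chi_k')^2\to0 .$$

Each term is nonnegative, so each tends to zero. By Cauchy–Schwarz, 𝓘(χ_k e_i, Y) → 0. But this quantity equals −∫⟨R(e_i,γ′)γ′,Y⟩ for every k. As Y is arbitrary, γ is flat. ∎

**Lemma 2.2.** *Let v be a tangent vector of a hyperkähler manifold.*

*(i) Σ_{q=I,J,K} ⟨R(qv,v)v, qv⟩ = 0.*

*(ii) If R(qv,v)v = 0 for q = I, J, K, then R(bv,av)cv = 0 for all a, b, c ∈ ℍ.*

*Proof.* Each R(x,y) commutes with ℍ. By pair symmetry, R(ux,uy) = R(x,y) for unit quaternions u.

Write R(x,y,z,w) = ⟨R(x,y)z,w⟩. The Bianchi identity gives

$$R(v,Iv,Jv,Kv)+R(v,Jv,Kv,Iv)+R(v,Kv,Iv,Jv)=0.$$

Apply J, K and I respectively to the last two arguments of the three terms. This gives (i). For (ii), if a ≠ 0 then R(bv,av)cv = |a|² c R(a⁻¹bv,v)v = 0. ∎

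We recall how this gives the result of [BY]. Along a stable closed geodesic, the three numbers 𝓘(qγ′,qγ′) are nonnegative with sum zero. So the parallel fields qγ′ lie in the null space of 𝓘 and are Jacobi fields. By (ii),

$$\text{in a hyperkähler 4-manifold, } R=0 \text{ along every stable closed geodesic.}\tag{2.1}$$

## 3. Proof of Theorem 1

By (2.1), Lemma 2.1 and openness, it suffices to prove the following.

**Proposition 3.1.** *For n = 2, 3 and small ε, the manifold (Xₙ, g_ε) has no flat geodesic.*

### 3.1 The metrics

We use the standard gluing construction (compare [D]). We give the details because we need the leading term.

Normalize dd^c so that the flat form is ω₀ = dd^c|z|². Calabi's metric on 𝒪_{ℙ^{n−1}}(−n), the resolution of ℂⁿ/ℤₙ, is dd^cψ(|z|²), where

$$\psi'(s)=(1+s^{-n})^{1/n},\qquad \psi(s)=s-\frac{s^{1-n}}{n(n-1)}+O(s^{1-2n}).$$

Its top power is ω₀ⁿ.

Let r be the flat distance to P, and fix a small r₀ > 0. Let χ(r) be a cutoff equal to 1 for r ≤ r₀ and to 0 for r ≥ 2r₀. Put ε_p = εa_p. Near p define

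$$\tilde\omega=\omega_0+dd^c\Big(\chi\cdot\big(\varepsilon_p^2\psi(r^2/\varepsilon_p^2)-r^2\big)\Big),$$

and put ω̃ = ω₀ elsewhere. We solve (ω̃ + dd^c u)ⁿ = cω₀ⁿ, where c = 1 + O(ε^{2n}) makes the total volumes agree. After division by ω̃ⁿ the equation reads

$$\Delta u+\mathcal Q(u)=e .$$

Here Δ is a constant multiple of the Laplacian of ω̃, and 𝒬 collects the terms of degree at least two in dd^c u. Both e and 𝒬(u) have mean zero.

Let ρ = ε + r. Let C^{k,α}_β be the scale-invariant weighted Hölder space of functions of size ρ^β. For u of mean zero we have, uniformly in ε,

$$\|u\|_{C^{6,\alpha}_{-1}}\le C\|\Delta u\|_{C^{4,\alpha}_{-3}}.\tag{3.1}$$

Indeed, otherwise Schauder estimates give a sequence with ε → 0, sup ρ|u| = 1 and ‖Δu‖ → 0. Rescale at a point where the supremum is attained. The limit is a nonzero harmonic function of one of three kinds.

- It is defined on T∖P, is O(1/r), and has mean zero.
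- It is defined on ℂⁿ∖{0} and is O(1/r).
- It is defined on Calabi's space and decays at infinity.

Singularities of size 1/r are removable because 1 < 2n − 2. The maximum principle then excludes all three cases, which proves (3.1).

In the norms of (3.1) we have ‖e‖ ≤ Cε^{2n}. For ‖u‖, ‖u′‖ ≤ ε³ we also have

$$\|\mathcal Q(u)-\mathcal Q(u')\|\le C\varepsilon^{-3}(\|u\|+\|u'\|)\,\|u-u'\|.$$

Since 2n > 3, the contraction principle gives a solution with ‖u‖ ≤ Cε^{2n}. The form ω_ε = ω̃ + dd^c u defines the Ricci-flat metric g_ε, and

$$\rho^j|\nabla^j(\omega_\varepsilon-\tilde\omega)|\le C\varepsilon^{2n}\rho^{-3}\le C\varepsilon\qquad(j\le4).$$

This has three consequences.

**(G1)** Near p, the metrics ε_p⁻² g_ε converge to Calabi's metric in C⁴ on compact sets.

**(G2)** For a large fixed K and small ε, Hess r² ≥ g_ε on {Kε ≤ r ≤ r₀}. This is because g_ε is within O(K^{−2n} + ε) of the flat metric there, in scale-invariant C¹ norm.

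**(G3)** Every sequence ε → 0 has a subsequence along which ε^{−2n}(ω_ε − ω₀) → dd^cφ in C⁴ on compact subsets of T∖P. The flat Laplacian of φ is constant, and near p,

$$\varphi=-m_p|z-p|^{2-2n}+\text{smooth},\qquad m_p=\frac{a_p^{2n}}{n(n-1)}>0 .$$

To see (G3), take a limit u₀ of ε^{−2n}u. It satisfies |u₀| ≤ C/r. The expansion of ψ gives the singular term of φ, and linearizing ω_εⁿ = cω₀ⁿ shows that φ has constant Laplacian. Hence u₀ has constant Laplacian near p, and its singularity is removable.

### 3.2 The linearized curvature vanishes on no line

**Lemma 3.2.** *Lift φ to ℂⁿ. In any affine unitary coordinates, put 𝒟 = ∂²/∂z₁∂z̄₁. Then 𝒟²φ does not vanish identically on any segment of the real line {(t,0,…,0)}.*

*Proof.* Let P̃ ⊂ ℂⁿ be the preimage of P, and put

$$h(z)=\sum_{p\in\tilde P}m_p\,\mathcal D^2|z-p|^{2-2n}.$$

The terms are O(|p|^{−2n−2}), so the series converges absolutely. The function 𝒟²φ + h is smooth, periodic and harmonic, hence constant. It suffices to show that h is constant on no segment of the line.

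Put Q_p = |z − p|². On the z₁-axis, Q_p = |z₁ − p₁|² + b_p², where b_p² = |p₂|² + … + |pₙ|². On that axis,

$$\mathcal D\,Q_p^{-k}=k^2Q_p^{-k-1}-k(k+1)\,b_p^2\,Q_p^{-k-2}.$$

Applying this twice gives, with constants α, β depending only on n,

$$h(t,0,\dots,0)=\sum_p m_p\Big(n^2(n-1)^2Q_p^{-n-1}+\alpha\, b_p^2Q_p^{-n-2}+\beta\, b_p^4Q_p^{-n-3}\Big).\tag{3.2}$$

Here Q_p(t) = t² − 2t Re p₁ + |p|² is a real monic quadratic polynomial.

For t in a bounded subset of ℂ and |p| large, we have |Q_p(t)| ≥ |p|²/2. Also b_p ≤ |p|. Thus (3.2) defines a meromorphic function of t ∈ ℂ.

Fix one of these polynomials Q and a root t₀ of it. A real monic quadratic Q_p that vanishes at t₀ equals Q, because its roots are t₀ and t̄₀. Only finitely many p have Q_p = Q, since |p|² = Q(0).

The terms with Q_p = Q add up to a polynomial in 1/Q. Its coefficient of Q^{−n−1} is n²(n−1)² Σ m_p > 0, so it is a nonconstant polynomial. The other terms sum to a function holomorphic near t₀. Hence (3.2) has a pole at t₀, and it cannot be constant on a real interval. ∎

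### 3.3 Proof of Proposition 3.1

Suppose there are unit-speed flat geodesics γ_ε for a sequence ε → 0. After passing to a subsequence, one of two cases holds.

*Case 1: each γ_ε meets {r ≥ r₀}.* Then arcs of the γ_ε converge in C¹ to a straight segment in T∖P. Choose affine unitary coordinates in which this segment lies on the real z₁-axis.

In Kähler geometry,

$$R_{i\bar jk\bar l}=-\partial_i\partial_{\bar j}g_{k\bar l}+O(|\partial g|^2).$$

So (G3) shows that ε^{−2n}R_{i j̄ k l̄} converges locally uniformly to −∂_i∂_{j̄}∂_k∂_{l̄}φ. The holomorphic sectional curvature of γ_ε′ is zero. Therefore 𝒟²φ = 0 on the segment, contradicting Lemma 3.2.

*Case 2: each γ_ε stays in {r < r₀}.* If r > Kε at some time, follow γ_ε in a direction in which the derivative of r² is nonnegative. By (G2), r eventually reaches r₀, which is impossible. So γ_ε stays in {r ≤ Kε}. By (G1) we obtain a bounded flat geodesic γ: ℝ → 𝒪(−n) of Calabi's metric.

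Let τ be the distance to the zero section. Calabi's metric has the form dτ² + A²η² + B²g_FS, where η is the Hopf connection form and, with s = |z|²,

$$A^2=s^n(1+s^n)^{(1-n)/n},\qquad B^2=(1+s^n)^{1/n}.$$

Both have positive derivative for s > 0. Hence, where τ > 0, the Hessian of τ is nonnegative, and it is positive on vectors tangent to the level sets.

It follows that τ∘γ is convex. It is bounded, so it is constant, and the strict positivity forces the constant to be zero. Thus γ lies in the zero section. This is the fixed set of a circle of isometries, so it is a totally geodesic Fubini–Study ℙ^{n−1}. Its holomorphic sectional curvature is positive, so γ is not flat, a contradiction. ∎

## 4. Proof of Theorem 2

We use standard properties of relatively compact subanalytic sets [BM]. They have finite stratifications, finite topological type, and finite measure in their own dimension. Their regular parts are subanalytic.

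Let M be the K3 surface and V = {R = 0}, a compact real analytic subset. The curvature solves the first-order elliptic system (d^∇ + d^{∇*})R = 0. If it vanished on a hypersurface, it would vanish identically by Cauchy–Kovalevskaya uniqueness. Hence dim V ≤ 2. Stratify V by finitely many connected analytic submanifolds.

**Totally geodesic strata.** Let Σ be a totally geodesic stratum of dimension 2, and let p ∈ Σ. The surface Σ is flat. By analyticity, exp_p: T_pΣ → M is everywhere a totally geodesic isometric immersion with image in V.

Divide T_pΣ by the group of Euclidean motions that preserve this map. The quotient is a complete flat surface, and by analyticity it maps injectively to V outside a null set. It therefore has finite area, so it is compact. These finitely many compact flat surfaces carry O(L²) families of closed geodesics of length at most L.

**The other geodesics.** Let 𝒢 be the geodesic vector field on the unit tangent bundle. Let Z be the set of unit vectors whose geodesics lie in V. It is the common zero set of the functions 𝒢^k|R|², k ≥ 0, so it is real analytic by the Noetherian property [F]. By (2.1), every stable closed geodesic is a closed orbit in Z.

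Remove from Z the vectors tangent to the compact flat surfaces found above. The remainder Z′ is subanalytic and flow-invariant.

We claim that dim Z′ ≤ 2. Let W ⊂ Z′ consist of the vectors w tangent to some stratum whose second fundamental form satisfies II(w,w) = 0. No totally geodesic 2-dimensional stratum contributes to W, so dim W ≤ 2. Outside a discrete set of times, a geodesic in V stays locally in one stratum. So each orbit in Z′ lies in W for almost all times. If dim Z′ > 2, then W would be a null set in the top-dimensional regular part of Z′. That part is an invariant manifold, so this contradicts Fubini's theorem.

Let Z₂ be the set of points near which Z′ is an analytic surface. It is invariant. Its complement in Z′ has dimension at most 1 and so contains finitely many closed orbits.

The Liouville form λ satisfies λ(𝒢) = 1 and ι_𝒢 dλ = 0. Hence λ is closed on the surface Z₂. The prime period ∮λ of a closed orbit therefore depends only on its free homotopy class in Z₂. Disjoint simple closed curves on a surface of finite type lie in finitely many free homotopy classes. So only finitely many prime periods occur in Z′.

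The closed orbits in Z′ are thus iterates of members of finitely many families. They contribute O(L) to N(L). ∎

## 5. The reduced functional: proof of Theorem 3(a)

We need a form of Bony's maximum principle [Bon].

**Lemma 5.1.** *Let X₁,…,X_k be smooth vector fields on an open subset of Euclidean space. Let f ≥ 0 be smooth, with ΣX_j²f ≤ C|∇f|. Then Z = {f = 0} is invariant under the local flow of every constant linear combination X of the X_j.*

*Proof.* Suppose a closed ball B with centre y meets Z only at z ∈ ∂B. We claim that X_j(z)·(z − y) = 0 for all j.

If not, put w = e^{−κ|x−y|²} − e^{−κ|z−y|²}. On a small closed ball U around z, we have ΣX_j²w > C|∇w| once κ is large. For small δ > 0, the function f − δw is positive on ∂U and zero at z. So it has an interior minimum. At that point

$$\sum X_j^2f\ge\delta\sum X_j^2w>C\delta|\nabla w|=C|\nabla f|,$$

a contradiction.

Now let x(t) be an integral curve of X starting in Z. Let d(t) be its distance to Z, and z a nearest point of Z. Apply the claim to the ball with diameter [x(t), z]. The upper right derivative of d² is then at most

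$$2\big(X(x)-X(z)\big)\cdot(x-z)\le C'd^2 .$$

By Gronwall's inequality, d ≡ 0. ∎

**The reduction.** Let γ be locally minimizing. Parametrize it at constant speed by ℝ/kℤ, with k so large that each arc γ|[i,i+1] lies in a small convex ball.

For x = (x_i) ∈ M^k near x⁰ = (γ(i)), let c_x be the closed broken geodesic with vertices x_i, as in [M, §16]. It solves the geodesic equation up to a finite-dimensional obstruction, namely its corners. Put

$$f(x)=\tfrac12\sum_i d(x_i,x_{i+1})^2,\qquad v_i=c_x'(i+),\qquad w_i=c_x'(i-).$$

The gradient of f is (w_i − v_i)_i. Local minimality, after rounding the corners, and Cauchy–Schwarz give f ≥ f(x⁰) near x⁰.

For ξ ∈ T_xM^k we have Hess f(ξ,ξ) = 𝓘(Y,Y), where Y is the broken Jacobi field along c_x with Y(i) = ξ_i. By the index lemma, Y is the unique minimizer of 𝓘 among fields with these values.

**The differential inequality.** For a ∈ ℍ define the vector field X_a(x) = (av_i)_i. For q ∈ {1, I, J, K} consider the field

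$$W_q(t)=q\,c_x'(t)+(t-i)\,q\,\mathcal P_t(v_{i+1}-w_{i+1}),\qquad t\in[i,i+1],$$

where 𝒫_t is parallel transport from time i+1. It satisfies W_q(i) = qv_i for every i. Hence

$$\operatorname{Hess}f(X_q,X_q)\le\mathcal I(W_q,W_q)=-\int\langle R(qc_x',c_x')c_x',qc_x'\rangle+O(|\nabla f|).\tag{5.1}$$

Sum over q and use Lemma 2.2(i). Since X²f = Hess f(X,X) + df(∇_X X), we obtain

$$\sum_qX_q^2f\le C|\nabla f|.$$

By Lemma 5.1, the minimum set Z = {f = f(x⁰)} is invariant under the local flow of every X_a.

**The minimum set.** On Z we have ∇f = 0, Hess f ≥ 0 and W_q = qc_x′. The right sides of (5.1) sum to zero, so equality holds in each. By the index lemma, each qc_x′ is a Jacobi field.

The covariant derivative of v₀ in the direction ξ is Y′(0+), and qc_x′ is parallel. Therefore, on Z and for all a ∈ ℍ,

$$R(av_0,v_0)v_0=0,\qquad \nabla_{X_a}v_0=0.\tag{5.2}$$

Put p = γ(0), v = γ′(0) and F(a) = exp_p(av). For small a, follow X_a from x⁰ for time s ∈ [0,1]. The point x₀(s) has velocity av₀(s), and v₀(s) is parallel by (5.2). So x₀(s) = F(sa).

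By (5.2) and Lemma 2.2(ii), s ↦ s·bv₀(s) is a Jacobi field along this geodesic for every b ∈ ℍ. Hence dF_a(b) = bv₀(1).

Thus, near 0, the differential of F is ℍ-linear and multiplies lengths by |v|. By analyticity this holds on all of ℍ. After rescaling the domain, F is a quaternionic flat containing γ. ∎

## 6. Hilbert schemes: proof of Theorem 3(b)

Let κ be the Ricci-flat Kähler form in an ample class of S. Normalize the holomorphic 2-form σ_S so that (κ, Re σ_S, Im σ_S) is a hyperkähler triple. Let κₙ and σₙ be the product forms on Sⁿ.

Put Y = Sⁿ/𝔖ₙ and M = S^{[n]}, and let π: M → Y be the Hilbert–Chow map. The form κₙ descends to a positive current on Y with continuous local potentials, also written κₙ. Put θ = π*κₙ. Its class is the pullback of an ample class, so it is a limit of Kähler classes.

We use the following facts from [Be]. The manifold M is irreducible holomorphic symplectic, with a form σ induced by σₙ. Its Beauville form q restricts to the intersection form on H²(S) ⊂ H²(M). In particular q(θ) = q(Re σ) > 0.

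We show that the Ricci-flat metric in any Kähler class close to [θ] has no quaternionic flat. A limit of quaternionic flats is a quaternionic flat, so this property is open among hyperkähler metrics. Theorem 3(b) then follows from 3(a).

Suppose instead that Ricci-flat forms ω_j with [ω_j] → [θ] admit quaternionic flats F_j. Rescale by factors tending to 1 so that q(ω_j) = q(Re σ). Then (ω_j, Re σ, Im σ) is a hyperkähler triple. The map F_j: ℍ = ℂ² → M is holomorphic, with F_j\*ω_j = ω₀ and F_j\*σ = σ₀, the standard forms. Put Φ_j = π∘F_j.

**Step 1: a pointwise inequality.** Let G be a holomorphic map from an open subset of ℂ² to Sⁿ with G\*σₙ = σ₀. For a unit vector e, this condition gives ⟨J dG(e), dG(Je)⟩ = 1. Therefore

$$G^*\kappa_n\wedge\omega_0=\tfrac12\big(|dG(e)|^2+|dG(Je)|^2\big)\,\omega_0^2=\Big(1+\tfrac12|J\,dG(e)-dG(Je)|^2\Big)\omega_0^2.\tag{6.1}$$

Outside a proper analytic subset, Φ_j lifts locally to a holomorphic map G into Sⁿ. This lift satisfies G\*σₙ = σ₀, for the following reason. The set M ×_Y Sⁿ is the closure of its part over reduced subschemes, because that closure is 𝔖ₙ-invariant and surjects onto M. The form σ − σₙ vanishes on that part. By Whitney's condition (a), it vanishes on every stratum of the closure. So it pulls back to zero under (F_j, G).

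Hence μ_j = Φ_j\*κₙ ∧ ω₀ − ω₀² is a nonnegative measure on ℂ².

**Step 2: μ_j has small average.** Write

$$\theta=c_j\omega_j+\eta_j+dd^cu_j,\qquad c_j=\frac{q(\theta,\omega_j)}{q(\omega_j)}\to1 .$$

Here u_j is continuous, and η_j is harmonic and q-orthogonal to the triple. So η_j has type (1,1) for I, J and K. Its pullback by F_j is therefore anti-self-dual, and F_j\*η_j ∧ ω₀ = 0. This gives

$$\mu_j=(c_j-1)\,\omega_0^2+dd^c(u_j\circ F_j)\wedge\omega_0 .$$

Integrate against a cutoff χ(z/R). Since u_j is bounded, the last term contributes O(R²), while the volume grows like R⁴. Letting R → ∞ shows that the infimum of μ_j over unit balls is at most C(c_j − 1). After translating the domains, we may assume μ_j(B₁) → 0.

**Step 3: a limit map.** Embed Y in a projective space. The Fubini–Study form pulls back to at most Cκₙ on Sⁿ. So the Fubini–Study energy of Φ_j on B_r is at most Cr⁴ + o(1).

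Schoen's ε-regularity theorem [S] bounds the gradient on B_{r/2} of a smooth harmonic map from B_r ⊂ ℝ⁴ to a fixed compact manifold, provided r⁻² times its energy is small. Holomorphic maps between Kähler manifolds are harmonic, so this applies for a small fixed r and all large j.

A subsequence therefore converges uniformly on B_{r/2} to a holomorphic map Φ into Y. The pulled-back local potentials converge uniformly, so

$$\Phi^*\kappa_n\wedge\omega_0=\omega_0^2.\tag{6.2}$$

**Step 4: the limit is symplectic.** Choose a small ball on which Φ = Σk_ν[G_ν], where the G_ν are holomorphic maps into disjoint charts of S with σ_S = dx∧dy. Write G_ν = (x^ν, y^ν). Let G be the corresponding lift of Φ to Sⁿ. For large j, exactly k_ν of the points (x_i, y_i) of Φ_j(z) lie in the ν-th chart.

The 1-form τ_j = Σx_i dy_i, summed over all n points, is well defined and holomorphic outside an analytic subset. The energy bound gives a uniform bound on ∫Σ|dy_i|². So τ_j is in L² and extends holomorphically, with dτ_j = σ₀.

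The contribution of the ν-th chart to τ_j is

$$x^\nu\,d\Big(\sum y_i\Big)+\sum(x_i-x^\nu)\,dy_i .$$

The holomorphic function Σy_i converges uniformly to k_ν y^ν, and the second sum tends to zero in L². Thus τ_j → Σk_ν x^ν dy^ν locally in L². Taking d gives G\*σₙ = σ₀.

**Step 5: contradiction.** By (6.1) and (6.2), dG is ℍ-linear. The symmetric form B = ∇dG is then ℍ-linear in each argument. Hence

$$IJ\,B(x,y)=B(Ix,Jy)=JI\,B(x,y),$$

and B = 0.

Some component of G therefore has a nonzero, parallel, ℍ-linear differential. It is a local homothety from ℂ² to S. So S is flat on an open set, and hence everywhere by analyticity. This is impossible for a K3 surface. ∎

## 7. Proof of Theorem 4

**The threefold.** Let Λ ⊂ ℂ³ be the lattice consisting of the four cosets of ℤ[i]³ represented by

$$0,\qquad\big(\tfrac12,\tfrac12,0\big),\qquad\big(0,\tfrac i2,\tfrac12\big),\qquad\big(\tfrac12,\tfrac{1+i}2,\tfrac12\big).\tag{7.1}$$

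Let s_j fix z_j and negate the other two coordinates. The group Γ = {1, s₁, s₂, s₃} preserves Λ. The quotient Y = ℂ³/(Λ⋊Γ) is projective, and the flat form Σdx_j∧dy_j defines an ample rational class on it.

If λ ∈ Λ has λ_j = 0, then z ↦ s_j z + λ fixes λ/2. Such vectors λ generate Λ. So Λ⋊Γ is generated by elements with fixed points, and Y is simply connected by Armstrong's theorem [A].

By [BKR], Y has a projective crepant resolution π: X → Y. Resolving quotient singularities does not change the fundamental group [K, Theorem 7.8]. So X is a simply connected threefold with trivial canonical bundle. Its Ricci-flat Kähler metrics have holonomy SU(3) [Be].

Take a smooth path of ample classes on X that converges, as t → 0, to the pullback of the flat class. Let g_t be their Ricci-flat metrics. By [T, Theorem 1.1], they converge smoothly, on compact sets away from the exceptional set, to the singular Ricci-flat metric of Y with continuous potentials. By uniqueness [EGZ], this is the flat orbifold metric.

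**A family of geodesics that avoids the singular set.** Let

$$\Pi=\{z_1=\tfrac14,\ z_2=\tfrac{1+i}4\}\subset\mathbb C^3 .$$

A point z has nontrivial stabilizer exactly when one of (0, 2z₂, 2z₃), (2z₁, 0, 2z₃), (2z₁, 2z₂, 0) lies in Λ. On Π these vectors are

$$\big(0,\tfrac{1+i}2,*\big),\qquad\big(\tfrac12,0,*\big),\qquad\big(\tfrac12,\tfrac{1+i}2,0\big).$$

None lies in a coset (7.1).

The group ℤ[i] translates z₃, and Π/ℤ[i] is compact. So some closed round tube 𝒯 around Π consists of points with trivial stabilizer. The lifts of g_t to 𝒯 converge uniformly to the Euclidean metric.

For w ∈ ½ + ℤ[i], the screw motion

$$\tau_w(z)=\big(\tfrac12-z_1,\ \tfrac{1+i}2-z_2,\ z_3+w\big)$$

belongs to Λ⋊Γ and preserves 𝒯.

**Minimizing the reduced length.** Let f_t(z) be the least g_t-length of a path in 𝒯 from z to τ_w z. It is a continuous function on the compact space 𝒯/ℤ[i], and it converges uniformly to

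$$f_0(z)=\big(|w|^2+4\operatorname{dist}(z,\Pi)^2\big)^{1/2}.$$

The minimum set of f₀ is the torus Π/ℤ[i]. As in [LR], compactness removes the need to know how the deformation breaks this degeneracy.

Take a minimum point of f_t and a path realizing its value, and extend the path periodically by τ_w. Every point of the extended path minimizes f_t. So, for small t, the path stays near Π, in the interior of 𝒯.

This path is shortest among all τ_w-periodic paths in 𝒯, so it is a geodesic. It projects to a closed geodesic of X. Every C⁰-nearby closed curve lifts to a τ_w-periodic path in 𝒯, so this closed geodesic is locally minimizing.

Do this for w = ½ + ik, k = 1,…,m. Along subsequences t → 0, the paths converge to lines in Π with these directions. The directions are pairwise nonparallel, and Γ preserves each up to sign. So the m closed geodesics have distinct images for small t. ∎
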